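\documentclass[11pt, a4paper]{amsart}

\usepackage[left=3cm, top=3cm,bottom=3cm,right=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[english]{babel}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}

\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Higher rank lattices in groups of piecewise-affine homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

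\begin{abstract}
Let $\Gamma$ be a lattice in $\SL_n(\R)$, $n\ge 3$. We prove that every action of $\Gamma$ by piecewise-affine homeomorphisms on a compact manifold of dimension less than $n$ factors through a finite group. The bound is optimal for every lattice. This is a case of a theorem on all simple Lie groups of higher rank, which gives the piecewise-affine version of Zimmer's conjecture for split groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact PL manifold, possibly with boundary. A homeomorphism of $M$ is called {\it piecewise-affine} if it is affine on each simplex of some finite subdivision of $M$. Such homeomorphisms form a group, denoted by $\PL(M)$.

Let $G$ be a connected simple real Lie group with finite centre and of real rank at least two. A {\it coarse root} of $G$ is a class of positively proportional restricted roots. As in \cite{BFH1}, we write $r(G)$ for the least number of coarse roots in the unipotent radical of a proper parabolic subgroup. It depends only on the restricted root system:
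$$
\begin{array}{c|cccccccc}
 & A_l & B_l,\ C_l,\ BC_l & D_l\ (l\ge4) & E_6 & E_7 & E_8 & F_4 & G_2\\ \hline
r(G) & l & 2l-1 & 2l-2 & 16 & 27 & 57 & 15 & 5
\end{array}
$$
If $G$ is split, then $r(G)$ is the least dimension of a flag manifold of $G$. In this case {\it Zimmer's conjecture}, in its form without an invariant volume, asserts that a lattice in $G$ has only finite actions on compact manifolds of dimension less than $r(G)$.

\vskip2mm
This conjecture is one of the main reasons for studying distortion in transformation groups. Non-uniform lattices of higher rank contain distorted elements \cite{LMR}, and Polterovich \cite{Pol} and Franks and Handel \cite{FH} used them to exclude area-preserving actions on surfaces. Guelman and Liousse \cite{GL} studied the same obstruction for piecewise-affine maps in dimension one. However, Banecki and Szarek \cite{BS} showed that irrational rotations are distorted in $\PL({\bf S}^1)$. So the presence of distorted elements does not by itself keep a lattice out of $\PL(M)$.

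For $C^2$ actions the conjecture stated above was proved by Brown, Fisher and Hurtado \cite{BFH1, BFH2, BFH3}; see \cite{ABZ} for non-split groups. Brown, Damjanovi\'c and Zhang \cite{BDZ} treated $C^1$ actions in dimensions below the real rank. Much less has been known in $\PL(M)$. The circle is settled, for arbitrary homeomorphisms in \cite{Witte, DH} and for piecewise-affine actions of Kazhdan groups in \cite{LMT, Cor}. Ye \cite{Ye} treated finite index subgroups of $\SL_n(\Z)$, $n\ge5$, on surfaces other than the torus and the Klein bottle. The results in higher dimensions of which we are aware require either a pointwise fixed submanifold \cite{CR} or large finite subgroups of the lattice \cite{BV}.

\vskip2mm
Throughout the paper $G$ is as above and $\Gamma$ is a lattice in $G$, cocompact or not. Our result is the following.

\begin{thm}
If $M$ is a compact PL manifold with $\dim M\le r(G)$, then every homomorphism $\Gamma\to\PL(M)$ has finite image.
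\end{thm}

The theorem includes the critical dimension $r(G)$, in which lattices in split groups do have infinite analytic actions. For instance, no such $\Gamma$ has an infinite piecewise-affine action on a compact surface, although $\SL_3(\Z)$ acts analytically on the sphere. On the other hand, $\SL_n(\R)$ acts faithfully by locally affine maps on the Hopf manifold $(\R^n\setminus\{0\})/(v\sim 2v)$, and on its products with tori. This gives the exact answer for two families of groups.

\begin{cor}
A lattice in $\SL_n(\R)$, $n\ge3$, has a piecewise-affine action with infinite image on some compact $d$-manifold if and only if $d\ge n$. For a lattice in $\Sp_{2n}(\R)$, $n\ge2$, the condition is $d\ge 2n$.
\end{cor}

For the other groups we do not claim that the bound is optimal.

The overall scheme of the proof is that of \cite{BFH1}, and its last step (Lemma \ref{L4}) follows \cite{BDZ}. The central step of the scheme is the theorem of Brown, Rodriguez Hertz and Wang \cite{BRHW} that non-resonance implies invariance, a descendant of the invariance principle of \cite{Led, AV}. That theorem rests on Pesin theory, which is not available here: the derivative is discontinuous, and the relevant measures may concentrate near its discontinuities or on them. We make the derivative continuous by passing to a space of flags (Lemma \ref{L1}), and on that space we prove invariance by a direct count of information which uses no stable manifolds (Lemma \ref{L2}). The critical dimension is then excluded because the Jacobians lie in a finitely generated group (Lemma \ref{L3}). There we use a spectral gap argument for commuting subgroups, of the kind familiar from \cite{Popa}.

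\section{Proofs}

We begin with notation and the results to be quoted. Then we state four lemmas and derive the theorem from them. The lemmas are proved afterwards.

By doubling $M$ and passing to a subgroup of finite index, we may assume that $M$ is closed and connected, of dimension $d\ge1$. Fix an action $\Gamma\to\PL(M)$ and a triangulation of $M$. Identify each $d$-simplex with the standard simplex in $\R^{d+1}$, and give $M$ the resulting path metric $\rho$. An affine piece of an element of $\PL(M)$ is then given by a matrix in $\GL_{d+1}(\R)$ preserving the sum of the coordinates. Its derivative is the restriction of this matrix to the hyperplane where the sum vanishes, which we identify with $\R^d$.

Let $|\gamma|$ be a word length on $\Gamma$. Let $A\subset G$ be a maximal connected split torus, and let $\mathfrak g^\beta\subset\mathfrak g$ be its root spaces. For a Borel fundamental domain $\cF\subset G$ of $\Gamma$, of Haar measure one, write
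$$
g=\{g\}[g],\qquad \{g\}\in\cF,\quad [g]\in\Gamma .
$$
By \cite{LMR} and \cite[Section 2]{Sha} we can choose $\cF$ so that
\begin{equation}\label{int}
g\mapsto\sup_{h\in B}|[hg]|\quad\text{belongs to $L^2(\cF)$ for every compact $B\subset G$.}
\end{equation}

If $X$ is a compact metrizable $\Gamma$-space, then $G$ acts on $\cF\times X$ by $h(g,x)=(\{hg\},[hg]x)$. We call a probability measure $\mu$ on $\cF\times X$ {\it admissible} if it is $A$-invariant, $A$-ergodic and projects to Haar measure on $\cF$. Let $\mu_g$, $g\in\cF$, be its conditional measures on $X$, and put $\mu_g=[g]^{-1}_*\mu_{\{g\}}$ for $g\in G$. Then $\mu$ is invariant under $h\in G$ if and only if $\mu_{hg}=\mu_g$ for almost every $g$.

A continuous cocycle $D\colon\Gamma\times X\to\GL_d(\R)$ induces the cocycle $D([hg],x)$ over this action. Its Lyapunov exponents with respect to an admissible measure are homomorphisms $A\to\R$. We call $D$ {\it subexponential} if for every $\eps>0$ there is $C_\eps$ with $\|D(\gamma,x)\|\le C_\eps e^{\eps|\gamma|}$ for all $\gamma$ and $x$.

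We shall use the following known results.

\begin{itemize}
\item[(A)] If a continuous linear cocycle over a compact metrizable $\Gamma$-space is not subexponential, then it has a non-zero Lyapunov exponent for some admissible measure. This is the theorem of Brown, Fisher and Hurtado on growth of cocycles \cite{BFH3}, followed by passage to an ergodic component. It was first proved for derivative cocycles of cocompact lattices \cite{BFH1} and of $\SL_n(\Z)$ \cite{BFH2}.

\item[(B)] If $d\le r(G)$, then the exponents of a continuous cocycle $\Gamma\times X\to\GL_d(\R)$ with respect to a $G$-invariant measure vanish. This is Zimmer's cocycle superrigidity \cite{Zim, FM}, since $\mathfrak g$ has no non-trivial representation of dimension at most $r(G)$.

\item[(C)] Suppose that a subalgebra $\mathfrak h\subset\mathfrak g$ contains the Lie algebra of $A$ and the root spaces of all but at most $r(G)$ coarse roots. Then the coarse roots whose root spaces lie in $\mathfrak h$ are exactly those of a parabolic subalgebra, possibly $\mathfrak g$ itself \cite{BFH1}.

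\item[(D)] If a compact Lie group contains a dense homomorphic image of $\Gamma$, then all its homogeneous spaces of positive dimension have dimension greater than $r(G)$. This follows from the theorems of Margulis \cite{Mar}; see \cite{BFH1}.

\item[(E)] Let $\tau$ be a representation of $\Gamma$ on an $L^p$ space, $1<p<\infty$, with $\|\tau(\gamma)\|\le C_\eps e^{\eps|\gamma|}$ for every $\eps>0$. Then there is a projection $\Pi$ onto the invariant vectors, with $\Pi\tau(\gamma)=\Pi$, which is a norm limit of finite convex combinations of the operators $\tau(\gamma)$. This is strong property (T) \cite{Laf, LS, Sal}.
\end{itemize}

\begin{lem}\label{L1}
There exist a compact metrizable $\Gamma$-space $X$, a continuous equivariant surjection $\pi\colon X\to M$, a choice of a $d$-simplex $\sigma(x)\ni\pi(x)$ for $x\in X$, and a cocycle $c\colon\Gamma\times X\to\GL_{d+1}(\R)$ with the following properties.
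\begin{itemize}
\item[(i)] The matrix $c(\gamma,x)$ represents an affine piece of $\gamma$ at $\pi(x)$, from $\sigma(x)$ to $\sigma(\gamma x)$, and every piece occurs. The data $c(\gamma,x)$, $\sigma(x)$, $\sigma(\gamma x)$ are constant on the atoms of a clopen partition $\cP_\gamma$ of $X$. Both $\log\#\cP_\gamma$ and $\log\|c(\gamma,x)^{\pm1}\|$ are at most $C(1+|\gamma|)$.
\item[(ii)] To every $x\in X$ there correspond, in a Borel way, a flag
$$
0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_k=\R^{d+1}
$$
and unit vectors $v_j(x)\in W_j/W_{j-1}$, with $v_1(x)$ proportional to $\pi(x)$. The matrix $c(\gamma,x)$ maps the flag of $x$ to that of $\gamma x$, and $v_j(x)$ to a positive multiple of $v_j(\gamma x)$.
\item[(iii)] Call the pair formed by $\sigma(x)$ and the flag the {\rm type} of $x$. There are countably many types, and $x$ is determined by its type and the vectors $v_j(x)$.
\item[(iv)] If $k=1$, then every $\gamma\in\Gamma$ is affine near $\pi(x)$, and $\pi^{-1}(\pi(x))=\{x\}$.
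\end{itemize}
\end{lem}

From now on $X$ is this space, and $D(\gamma,x)\in\GL_d(\R)$ is the derivative of the piece $c(\gamma,x)$. Let $\mu$ be admissible. Then $k$ is almost everywhere constant, and each of the invariant bundles $W_j/W_{j-1}$ has an Oseledets splitting $\bigoplus_\lambda E_j^\lambda$ for the action of $A$. The invariant line $\R v_j$ lies in one summand, say $E_j^{\lambda_j}$. For each $j$ list the exponents $\lambda$ of $W_j/W_{j-1}$ with multiplicity and delete one copy of $\lambda_j$. The resulting differences $\lambda-\lambda_j$ will be called the {\it effective exponents} of $\mu$. There are $d+1-k$ of them. If $k=1$, then $\lambda_1=0$ and they are the exponents of $D$.

\begin{lem}\label{L2}
Let $\mu$ be admissible, and let $\beta$ be a restricted root. If no effective exponent of $\mu$ is a positive multiple of $\beta$, then $\mu$ is invariant under $\exp\mathfrak g^\beta$.
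\end{lem}

\begin{lem}\label{L3}
Let $\mu$ be admissible with $k=1$, and invariant under a connected subgroup $S\subset G$ locally isomorphic to $\SL_2(\R)$. If $a\in A$ commutes with $S$, then the exponents of $D$ are not all negative at $a$.
\end{lem}

\begin{lem}\label{L4}
If $D$ is subexponential, then the closure of the image of $\Gamma$ in ${\rm Homeo}(M)$ is a compact Lie group.
\end{lem}

{\it Proof of the theorem.} Suppose that $D$ is not subexponential. By (A) it has a non-zero exponent for some admissible measure $\mu$. Let $\mathfrak h$ be the Lie algebra of the stabilizer of $\mu$ in $G$. By Lemma \ref{L2}, $\mathfrak h$ contains the root spaces of all but at most $d+1-k\le r(G)$ coarse roots. By (C), the missing coarse roots are those outside a parabolic subalgebra $\mathfrak q$.

The root spaces generate $\mathfrak g$, and $\mu$ is not $G$-invariant by (B). Hence $\mathfrak q\ne\mathfrak g$, so at least $r(G)$ coarse roots are missing. It follows that $k=1$, that $d=r(G)$, that $\mathfrak q$ is maximal, and that every exponent of $D$ is a positive multiple of a root outside $\mathfrak q$.

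Since the rank is at least two, the Levi factor of $\mathfrak q$ has a pair of opposite roots $\pm\alpha$. An $\mathfrak{sl}_2$-triple associated with $\alpha$ gives a subgroup $S$ preserving $\mu$. Choose $a\in A$ at which the roots of the Levi factor vanish and the roots outside $\mathfrak q$ are negative. Then $a$ commutes with $S$, and all exponents of $D$ are negative at $a$. This contradicts Lemma \ref{L3}.

Thus $D$ is subexponential. By Lemma \ref{L4}, the image of $\Gamma$ is dense in a compact Lie group acting faithfully on $M$. The orbits of this group have dimension at most $d\le r(G)$, so they are finite by (D). Therefore its identity component is trivial and the group is finite. $\square$

\vskip4mm
{\it Proof of Lemma \ref{L1}.} For every $\gamma\in\Gamma$ choose a subdivision of $M$ each simplex of which is mapped affinely into a simplex of $M$. The coordinates of all their vertices, and of the images of these vertices, lie in a countable field $K\subset\R$. Finite unions of $d$-simplices with vertices defined over $K$ form a countable Boolean algebra, in which sets of lower dimension are disregarded. The group $\Gamma$ acts on this algebra. Let $X$ be its space of ultrafilters.

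The members of $x\in X$ have exactly one common point $\pi(x)$. Moreover, $x$ contains exactly one $d$-simplex of every subdivision defined over $K$. This defines $\sigma(x)$ and the locally constant cocycle $c$. For a generator $\gamma$, let $\cP_\gamma$ be given by the chosen subdivision. For a general $\gamma$, take the common refinement of the pullbacks of these partitions along a shortest word. This proves (i).

Call a non-zero linear form $\ell$ on $\R^{d+1}$, defined over $K$, {\it positive at $x$} if $\sigma(x)\cap\{\ell\ge0\}$ belongs to $x$. Exactly one of $\pm\ell$ is positive at $x$, and these signs together with $\sigma(x)$ determine $x$. Finitely many positive forms always take positive values at a common point.

Suppose that $W_{j-1}\ne\R^{d+1}$ has been constructed and is defined over $K$. By compactness there is a unit vector $v_j\in\R^{d+1}/W_{j-1}$ on which all positive forms vanishing on $W_{j-1}$ are non-negative. It is unique, since for two distinct unit vectors some form over $K$ is positive on one and negative on the other. Let $W_j/W_{j-1}$ be the smallest subspace defined over $K$ that contains $v_j$.

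If a form $\ell$ over $K$ vanishes on $W_{j-1}$ but not on $W_j$, then $\ell(v_j)\ne0$, and $\ell$ is positive at $x$ exactly when $\ell(v_j)>0$. This gives (iii). The vector $v_j$ depends continuously on $x$ on each set where $W_{j-1}$ is fixed, so the construction is Borel. It is equivariant, since $\ell$ is positive at $\gamma x$ exactly when $\ell\circ c(\gamma,x)$ is positive at $x$. This gives (ii). Finally, $k=1$ means that $\pi(x)$ lies on no hyperplane defined over $K$, which gives (iv). $\square$

\vskip4mm
{\it Proof of Lemma \ref{L2}.} Let $u(s)=\exp(s\xi)$ with $\xi\in\mathfrak g^\beta$, and suppose that $u(1)$ does not preserve $\mu$. We shall encode $T$ random bits in a small number $s$ and draw a point $x$ from $\mu_{u(s)g}$. Then we estimate in two ways how much the itinerary of $x$ along $\ker\beta$ says about the bits.

We write $H(\nu,\cQ)$ for the entropy of a partition $\cQ$ with respect to a measure $\nu$. For random variables, $H(\cdot\mid\cdot)$ and $I(\cdot\,;\cdot\mid\cdot)$ denote conditional entropy and conditional mutual information. We often use {\it continuity of translations}: if $f$ is measurable on $G$, then $f(u(s)g)\to f(g)$ as $s\to0$, in measure on every set of finite Haar measure.

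For $h,g\in G$ put
$$
\cP(h,g)=[g]^{-1}\cP_{[h\{g\}]}.
$$
The atom of $\cP(h,g)$ containing $x$ determines the matrix $c([hg],x)\,c([g],x)^{-1}$ and the simplices $\sigma([g]x)$ and $\sigma([hg]x)$. For fixed $h$, the partition $\cP(h,g)$ takes countably many values, and $\log\#\cP(h,g)$ is integrable over $\cF$ by \eqref{int}.

\vskip2mm
{\it Step 1: the random variables.} Since $u(1)$ does not preserve $\mu$, strict concavity of entropy gives a finite clopen partition $\cQ$ of $X$ with
\begin{equation}\label{kappa}
2\kappa:=\int_\cF\Big(H\big(\tfrac12\mu_g+\tfrac12\mu_{u(1)g},\cQ\big)-\tfrac12H(\mu_g,\cQ)-\tfrac12H(\mu_{u(1)g},\cQ)\Big)\,dg>0 .
\end{equation}
Choose $b\in A$ with $\theta:=e^{-\beta(b)}\le1/2$. By continuity of translations we may take $\theta$ so small that the integral in \eqref{kappa} remains at least $\kappa$ when each $\mu_{u(i)g}$, $i=0,1$, is replaced by an average of the measures $\mu_{u(i+s)g}$, $0\le s\le2\theta$, with weights independent of $g$.

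Choose $a\in\ker\beta$ at which no effective exponent vanishes, except for the multiples of $\beta$. By assumption these multiples are non-positive. After replacing $a$ by a power, every effective exponent $\chi$ satisfies
\begin{equation}\label{alt}
\chi(b)\le0\qquad\text{or}\qquad|\chi(a)|\ge\chi(b)+1 .
\end{equation}
Put $\eps=\kappa/(3d+2)$. A large integer $m$ will be fixed in Step 2, and after that $T$ will tend to infinity.

Let $g$ be uniformly distributed in $\cF$, and let $\omega=(\omega_1,\dots,\omega_T)$ be uniformly distributed in $\{0,1\}^T$ and independent of $g$. Set
$$
s=\sum_{t=1}^T\omega_t\theta^{m+t}\in[0,\theta^m].
$$
Given $g$ and $\omega$, let $x\in X$ have distribution $\mu_{u(s)g}$. Define
$$
g_1=b^{m+1}g,\qquad g_{t+1}=b\,u(\omega_t)\,g_t,\qquad s_t=\sum_{i=t}^T\omega_i\theta^{i-t}\in[\omega_t,\omega_t+2\theta].
$$
Then $g_t$ depends only on $g$ and $\omega_{<t}=(\omega_1,\dots,\omega_{t-1})$, and $\{g_t\}$ is uniformly distributed and independent of $\omega$. Moreover
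\begin{equation}\label{shift}
b^{m+t}u(s)g=u(s_t)g_t .
\end{equation}
Since $\mu$ is $b$-invariant, the distribution of $x_t:=[g_t]x$ given $g$ and $\omega$ is $\mu_{u(s_t)\{g_t\}}$.

Let $P_t$ be the atom containing $x$ of the partition
$$
\cR(g_t):=[g_t]^{-1}\cQ\vee\cP(b,g_t)\vee\cP(bu(1),g_t).
$$
By the choice of $\theta$,
\begin{equation}\label{bit}
H(\omega_t\mid g,\omega_{<t},P_t)\le\log2-\kappa\qquad\text{for $1\le t\le T$.}
\end{equation}

For points of $X$ of the same type put $\dist(x,x')=\max_j\|v_j(x)-v_j(x')\|$, and for points of different types put $\dist(x,x')=2$. By Lemma \ref{L1}, $X$ is Borel isomorphic to a Borel subset of a countable disjoint union of products of spheres, each product having dimension at most $d$. Enumerate the types. Divide the points of each type into at most $Ce^{d\eps T}$ numbered Borel sets of diameter at most $e^{-\eps T}$.

Put $\cS^N(g)=\bigvee_{0\le i<N}\cP(a,a^ig)$. Let $Z_1$ be the atom of $\cS^{2T}(a^{-T}g)$ containing $x$. Let $Z_2$ consist of
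\begin{itemize}
\item the minimum of $T$ and the index of the type of $x$;
\item the atom of $\cP(b^{m+1},g)$ containing $x$;
\item the numbers of the small sets containing $x$, $[a^Tg]x$ and $[a^{-T}g]x$.
\end{itemize}
Set $Z=(Z_1,Z_2)$.

\vskip2mm
{\it Step 2: an upper bound.} We claim that for a suitable $m$
\begin{equation}\label{upper}
I(\omega;Z\mid g)\le(3d+1)\eps T+o(T).
\end{equation}
Counting values gives $H(Z_2\mid g)\le3d\eps T+o(T)$, so it remains to consider $Z_1$.

The sequence $F_N=\int_\cF H(\mu_g,\cS^N(g))\,dg$ is subadditive. Let $h_0=\inf_N F_N/N$, and fix $N$ with $F_N<N(h_0+\eps/4)$. The distribution of $x$ given $g$ is the average $\bar\mu_g$ of the measures $\mu_{u(s)g}$ over $\omega$. By continuity of translations and integrability of $\log\#\cP(a,g)$, we can fix $m$ so large that, for every $T$,
$$
\int_\cF H(\bar\mu_g,\cS^N(g))\,dg\le N(h_0+\eps/4),
$$
and that, for every $s\in[0,\theta^m]$,
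\begin{equation}\label{close}
\int_{\{g\in\cF\,:\ \cP(a,u(-s)g)\ne\cP(a,g)\}}\log\#\cP(a,g)\,dg\le\eps/4 .
\end{equation}

Since $a$ commutes with $u(s)$, we have $\bar\mu_{ag}=\bar\mu_g$. Cutting the time interval into blocks of length $N$, we obtain
$$
H(Z_1\mid g)\le(2T+N)(h_0+\eps/4).
$$
On the other hand, for fixed $\omega$, invariance of Haar measure on $G/\Gamma$ gives
$$
\int_\cF H\big(\mu_{u(s)g},\cS^{2T}(a^{-T}g)\big)\,dg=\int_\cF H\big(\mu_g,\cS^{2T}(u(-s)g)\big)\,dg\ge F_{2T}-2T\cdot\eps/4 .
$$
For the inequality we compared $\cP(a,u(-s)a^ig)$ with $\cP(a,a^ig)$ for each $i$, using \eqref{close}. Thus $H(Z_1\mid g,\omega)\ge2T(h_0-\eps/4)$. Hence $I(\omega;Z_1\mid g)\le\eps T+O(1)$, which proves \eqref{upper}.

\vskip2mm
{\it Step 3: the atoms $P_t$ are predictable.} Let $\cD_t=(g,Z,\omega_{<t},P_{<t})$. We claim that
\begin{equation}\label{pred}
\max_{1\le t\le T}H(P_t\mid\cD_t)\to0\qquad\text{as $T\to\infty$.}
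\end{equation}
All estimates in this step are uniform in $t$.

Fix a positive continuous probability density $\varphi$ on $G$, and let $\nu=\int_G\mu_g\,\varphi(g)\,dg$. The distributions of $x$ and $x_t$ are averages of the measures $\int_\cF\mu_{u(s')g}\,dg$ with $0\le s'\le2$. Since $\cF$ is contained in a compact set up to a set of small measure, these distributions are absolutely continuous with respect to $\nu$, uniformly in $t$ and $T$.

Let $x'$ be a copy of $x$ which is conditionally independent of $(\omega,x)$ given $\cD_t$. Put $x_t'=[g_t]x'$, and let $P_t'$ be the atom of $\cR(g_t)$ containing $x'$. We first show that
\begin{equation}\label{near}
\dist(x_t,x_t')\to0\quad\text{in probability.}
\end{equation}
With probability tending to one, the index of the type of $x$ is less than $T$, and then $x$ and $x'$ have the same type. The matrices
$$
C_+=c([a^Tg],x),\qquad C_-=c([a^{-T}g],x),\qquad C_t=c([g_t],x)
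$$
and the corresponding target simplices are determined by $\cD_t$, so they are the same for $x$ and $x'$. In particular, the images of $x$ and $x'$ under each of $[a^{\pm T}g]$ and $[g_t]$ again have the same type.

The point $y=u(s)(g,x)\in\cF\times X$ has distribution $\mu$. By \eqref{shift}, the matrices $C_\pm$ and $C_t$ differ from the values of the cocycle for $a^{\pm T}$ and $b^{m+t}$ at $y$ by a factor on each side. These factors are values of the cocycle for elements $u(s')$, $0\le s'\le2$, over uniformly distributed points of $\cF$, or their inverses. So they and their inverses are bounded in probability.

Fix $j$, and transport the Oseledets splitting of $W_j/W_{j-1}$ from $y$ to $(g,x)$ by the cocycle for $u(-s)$. Write $w_\lambda$ for the components of a vector $w$ in the transported splitting. The Oseledets theorem gives, with probability tending to one and for all $w$,
\begin{equation}\label{osel}
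\|C_\pm w_\lambda\|=e^{\pm T\lambda(a)+o(T)}\|w_\lambda\|,\qquad\|C_tw_\lambda\|=e^{t\lambda(b)+o(T)}\|w_\lambda\| .
\end{equation}
The projections onto the summands of this splitting, and of its images under $C_\pm$, are bounded in probability, because $y$ and $a^{\pm T}y$ have distribution $\mu$.

Let $v=v_j(x)$ and $v'=v_j(x')$, so that $v=v_{\lambda_j}$. The following estimates hold with probability tending to one. Since $x$ and $x'$ lie in the same small set,
\begin{equation}\label{b1}
\|(v'-v)_\lambda\|\le e^{-\eps T+o(T)}\quad\text{for all $\lambda$.}
\end{equation}
In the same way, the directions of $C_\pm v'$ and $C_\pm v$ are $e^{-\eps T}$-close. Hence $\|C_\pm v'_\lambda\|\le\|C_\pm v'_{\lambda_j}\|$ for both signs, and \eqref{osel} yields
\begin{equation}\label{b2}
\|(v'-v)_\lambda\|=\|v'_\lambda\|\le e^{-T|(\lambda-\lambda_j)(a)|+o(T)}\quad\text{for $\lambda\ne\lambda_j$.}
\end{equation}
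By \eqref{osel} again,
$$
\frac{\|C_t(v'-v)_\lambda\|}{\|C_tv\|}\le e^{t(\lambda-\lambda_j)(b)+o(T)}\,\|(v'-v)_\lambda\| .
$$
If $(\lambda-\lambda_j)(b)\le0$, the right hand side tends to zero by \eqref{b1}. Otherwise it does so by \eqref{alt} and \eqref{b2}. This proves \eqref{near}.

Now let $\eta>0$. With probability at least $1-\eta$, the partition $\cR(\{g_t\})=[g_t]\cR(g_t)$ belongs to a fixed finite family. The measure $\nu$ is inner regular for the metric $\dist$. So, by uniform absolute continuity, there is a set which contains each of $x_t$ and $x_t'$ with probability at least $1-\eta$, and which meets every atom of every partition in this family in a $\dist$-compact set. Sufficiently close points of this set lie in the same atoms. Together with \eqref{near}, this shows that the probability $\delta$ of the event $P_t\ne P_t'$ tends to zero. By conditional independence and Fano's inequality,
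$$
H(P_t\mid\cD_t)=H(P_t\mid\cD_t,P_t')\le-\delta\log\delta-(1-\delta)\log(1-\delta)+\mathbb E\big({\bf 1}_{P_t\ne P_t'}\log\#\cR(g_t)\big).
$$
The variable $\log\#\cR(g_t)$ is integrable, and its distribution depends on neither $t$ nor $T$. This proves \eqref{pred}.

\vskip2mm
{\it Step 4: a lower bound.} Reveal the variables in the order $P_1,\omega_1,P_2,\omega_2,\dots$ The chain rule, \eqref{bit} and \eqref{pred} give
$$
H(\omega\mid g,Z)\le\sum_{t=1}^T\big(H(P_t\mid\cD_t)+H(\omega_t\mid\cD_t,P_t)\big)\le T(\log2-\kappa)+o(T).
$$
Since $H(\omega\mid g)=T\log2$, we get $I(\omega;Z\mid g)\ge\kappa T-o(T)$. As $\kappa=(3d+2)\eps$, this contradicts \eqref{upper}. $\square$

\vskip4mm
{\it Proof of Lemma \ref{L3}.} Suppose that all exponents of $D$ are negative at $a$. By Lemma \ref{L1}(iv) we may regard the $\mu_g$ as measures on $M$, carried by points near which every $\gamma\in\Gamma$ is affine.

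We first show that these measures have atoms. Choose $N$ with $\int\log\|D([a^Ng],x)\|\,d\mu<0$. Let $\ell_r(g,x)$ be the logarithm of the Lipschitz constant of $[a^Ng]$ on the ball $B(x,r)\subset M$. By dominated convergence, $\int\ell_r\,d\mu<0$ for some $r>0$. Hence there is a set of positive measure on which the Birkhoff sums of $\ell_r$ under $a^N$ tend to $-\infty$ and are bounded above by a constant $R\ge0$. For $(g,x)$ in this set, induction on $i$ shows that $[a^{iN}g]$ maps $B(x,re^{-R})$ into the ball of radius $r$ about $[a^{iN}g]x$, and that the diameters of these images tend to zero. After shrinking the set, we may assume that $\mu_g(B(x,re^{-R}))\ge\eta>0$ on it.

For $g\in\cF$ let $f_\delta(g)$ be the supremum of the $\mu_g$-measures of balls of radius $\delta$. We have found a set of $g$ of positive measure on which $\liminf_if_\delta(\{a^{iN}g\})\ge\eta$ for every $\delta>0$. By Fatou's lemma, $\int_\cF f_\delta\,dg$ is bounded away from zero as $\delta\to0$. Thus $\mu_g$ has atoms for a set of $g$ of positive measure. Since $A$ is ergodic on $G/\Gamma$, this holds for almost every $g$, and the finite set $\Omega(g)$ of atoms of maximal mass has constant cardinality.

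For $h$ in the stabilizer of $\mu$ we have $\Omega(hg)=\Omega(g)$ almost everywhere. So
$$
J(h,g)=\sum_{x\in\Omega(g)}\log|\det D([hg],x)|,\qquad g\in\cF,
$$
is an additive cocycle for the action of this stabilizer on $\cF=G/\Gamma$. The Birkhoff averages of $J(a,\cdot)$ converge to $\#\Omega$ times the sum of the exponents at $a$. Therefore
\begin{equation}\label{neg}
\int_\cF J(a,g)\,dg<0 .
\end{equation}

The finitely many generators of $\Gamma$ have finitely many affine pieces. So the numbers $\log|\det D(\gamma,x)|$ lie in a finitely generated subgroup of $\R$, and their coordinates in a basis of this subgroup are $O(|\gamma|)$. The coordinates of $J$ are integer-valued cocycles. By \eqref{neg}, one of them, say $n(h,g)$, satisfies $\chi:=\int_\cF n(a,g)\,dg\ne0$. By \eqref{int}, the functions $n_h=n(h,\cdot)$ are bounded in $L^2(G/\Gamma)$ when $h$ ranges over a compact set.

The one-parameter group $(a^t)_{t\in\R}$ commutes with $S$, so the cocycle identity gives
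\begin{equation}\label{comm}
n_{a^t}\circ h-n_{a^t}=n_h\circ a^t-n_h\qquad\text{for $h\in S$.}
\end{equation}
Let $L^2_0$ be the space of functions in $L^2(G/\Gamma)$ with mean zero. Some tensor power of the representation of $G$ on $L^2_0$ is contained in a multiple of the regular representation \cite{Cow}. Hence the closed non-amenable subgroup $S$ has no almost invariant vectors in $L^2_0$. That is, there are a compact set $B\subset S$ and a constant $C$ with
$$
\|f\|_2\le C\sup_{h\in B}\|f\circ h-f\|_2\qquad\text{for $f\in L^2_0$.}
$$
By \eqref{comm}, the cocycle $t\mapsto n_{a^t}-\chi t\in L^2_0$ is therefore bounded. A bounded cocycle in a Hilbert space is a coboundary, so
$$
n_{a^t}=\chi t+\psi\circ a^t-\psi
$$
for some real function $\psi$. Since $n_{a^t}$ takes integer values, $e^{2\pi i\psi}$ is an eigenfunction of the flow $a^t$ on $G/\Gamma$, with eigenvalue $e^{-2\pi i\chi t}$. This flow is mixing by Moore's theorem (see \cite{Zim}). Hence $\chi=0$, a contradiction. $\square$

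\vskip4mm
{\it Proof of Lemma \ref{L4}.} Fix $p'>d(d+1)$ and put $p=p'+d$. Let $\Gamma$ act by $\tau(\gamma)q=(\gamma^{-1})^*q$ on the $L^p$ fields of quadratic forms on the $d$-simplices of $M$. Since $D$ is subexponential, (E) applies. Choose a finite convex combination $U$ of operators $\tau(\gamma)$ with $\|U-\Pi\|\le1/2$. Then $U^i-\Pi=(U-\Pi)^i$ has norm at most $2^{-i}$.

Let $q_0$ be the Euclidean form, and let $q=\Pi q_0$. This is an invariant field. For every $\eps>0$ there is $c_\eps>0$ with $U^iq_0\ge2c_\eps e^{-\eps i}q_0$ almost everywhere, for all $i$. By Chebyshev's inequality, the set where $q\ge c_\eps e^{-\eps i}q_0$ fails has volume $O((e^\eps/2)^{pi})$. Taking $e^{2\eps}<2$, we see that $q$ is positive definite almost everywhere and that $\Phi=\max(\|q\|,\|q^{-1}\|)$ belongs to $L^p$.

The Riemannian volume $V$ of $q$ is invariant, and its density lies between $\Phi^{-d/2}$ and $\Phi^{d/2}$. The derivative of $\gamma\in\Gamma$ satisfies $\|D\gamma\|^2\le\Phi\cdot(\Phi\circ\gamma)$. So H\"older's inequality gives
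$$
\int_M\|D\gamma\|^{p'}dx\le\int_M\Phi^{(p'+d)/2}(\Phi\circ\gamma)^{p'/2}\,dV\le\int_M\Phi^{p'+d/2}\,dV\le\int_M\Phi^p\,dx .
$$
By Morrey's inequality on each simplex, the elements of $\Gamma$ are uniformly H\"older with exponent $\zeta=1-d/p'>d/(d+1)$. Hence the closure $\mathcal K$ of the image of $\Gamma$ is a compact group, and $\rho'(x,y)=\max_{f\in\mathcal K}\rho(fx,fy)$ is an invariant metric with $\rho\le\rho'\le C\rho^\zeta$.

We conclude as in \cite{RS, Mal}. If $\mathcal K$ is not a Lie group, then by the standard reduction of the Hilbert--Smith problem it contains a copy $\Lambda$ of the $l$-adic integers for some prime $l$. The Hausdorff dimension of $(M,\rho')$ is at most $d/\zeta<d+1$, and the same holds for $M/\Lambda$ with the quotient metric. So the covering dimension of $M/\Lambda$ is at most $d$. But by Yang's theorem \cite{Yang} its integral cohomological dimension is $d+2$. This contradiction completes the proof. $\square$

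\begin{thebibliography}{99}

\bibitem{ABZ} J. An, A. Brown and Z. Zhang, {\it Zimmer's conjecture for non-split semisimple Lie groups}, preprint (2024).

\bibitem{AV} A. Avila and M. Viana, {\it Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. {\bf 181} (2010).

\bibitem{BS} J. Banecki and T. Szarek, {\it Distortion in the group of circle homeomorphisms}, arXiv preprint (2021).

\bibitem{BV} M. Bridson and K. Vogtmann, {\it Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. {\bf 86} (2011).

\bibitem{BDZ} A. Brown, D. Damjanovi\'c and Z. Zhang, {\it $C^1$ actions on manifolds by lattices in Lie groups}, Compos. Math. {\bf 158} (2022).

\bibitem{BFH1} A. Brown, D. Fisher and S. Hurtado, {\it Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. {\bf 196} (2022).

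\bibitem{BFH2} A. Brown, D. Fisher and S. Hurtado, {\it Zimmer's conjecture for actions of ${\rm SL}(m,\Z)$}, Invent. Math. {\bf 221} (2020).

\bibitem{BFH3} A. Brown, D. Fisher and S. Hurtado, {\it Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, arXiv:2105.14541.

\bibitem{BRHW} A. Brown, F. Rodriguez Hertz and Z. Wang, {\it Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. {\bf 196} (2022).

\bibitem{CR} D. Calegari and D. Rolfsen, {\it Groups of PL homeomorphisms of cubes}, Ann. Fac. Sci. Toulouse Math. {\bf 24} (2015).

\bibitem{Cor} Y. Cornulier, {\it Commensurating actions for groups of piecewise continuous transformations}, Ann. H. Lebesgue {\bf 4} (2021).

\bibitem{Cow} M. Cowling, {\it Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, in Lecture Notes in Math. {\bf 739}, Springer, 1979.

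\bibitem{DH} B. Deroin and S. Hurtado, {\it Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem{FM} D. Fisher and G. Margulis, {\it Local rigidity for cocycles}, in Surveys in Differential Geometry VIII, International Press, 2003.

\bibitem{FH} J. Franks and M. Handel, {\it Distortion elements in group actions on surfaces}, Duke Math. J. {\bf 131} (2006).

\bibitem{GL} N. Guelman and I. Liousse, {\it Distortion in groups of affine interval exchange transformations}, Groups Geom. Dyn. {\bf 13} (2019).

\bibitem{LS} T. de Laat and M. de la Salle, {\it Strong property (T) for higher-rank simple Lie groups}, Proc. Lond. Math. Soc. {\bf 111} (2015).

\bibitem{Laf} V. Lafforgue, {\it Un renforcement de la propri\'et\'e (T)}, Duke Math. J. {\bf 143} (2008).

\bibitem{Led} F. Ledrappier, {\it Positivity of the exponent for stationary sequences of matrices}, in Lecture Notes in Math. {\bf 1186}, Springer, 1986.

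\bibitem{LMT} Y. Lodha, N. Matte Bon and M. Triestino, {\it Property FW, differentiable structures and smoothability of singular actions}, J. Topol. {\bf 13} (2020).

\bibitem{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, {\it The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES {\bf 91} (2000).

\bibitem{Mal} I. Maleshich, {\it The Hilbert--Smith conjecture for H\"older actions}, Russian Math. Surveys {\bf 52} (1997).

\bibitem{Mar} G. Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Pol} L. Polterovich, {\it Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. {\bf 150} (2002).

\bibitem{Popa} S. Popa, {\it On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. {\bf 21} (2008).

\bibitem{RS} D. Repov\v s and E. \v S\v cepin, {\it A proof of the Hilbert--Smith conjecture for actions by Lipschitz maps}, Math. Ann. {\bf 308} (1997).

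\bibitem{Sal} M. de la Salle, {\it Strong property (T) for higher-rank lattices}, Acta Math. {\bf 223} (2019).

\bibitem{Sha} Y. Shalom, {\it Rigidity of commensurators and irreducible lattices}, Invent. Math. {\bf 141} (2000).

\bibitem{Witte} D. Witte, {\it Arithmetic groups of higher $\mathbb Q$-rank cannot act on $1$-manifolds}, Proc. Amer. Math. Soc. {\bf 122} (1994).

\bibitem{Yang} C.-T. Yang, {\it $p$-adic transformation groups}, Michigan Math. J. {\bf 7} (1960).

\bibitem{Ye} S. Ye, {\it Piecewise linear actions and Zimmer's program}, arXiv preprint.

\bibitem{Zim} R. Zimmer, {\it Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
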